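\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\vr}{\varrho}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

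\title[Global hydrodynamic limit of a Cucker--Smale particle system]
{Global hydrodynamic limit of the topological\\ Cucker--Smale particle system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 82C22, 35Q35; Secondary: 60K35, 35D30}
\keywords{flocking, hydrodynamic limit, topological interaction, Euler alignment system, global weak solutions}

\begin{abstract}
An isothermal Euler-flocking system is derived from a stochastic Cucker--Smale particle system in every dimension, for all times, and for arbitrary initial distributions of finite entropy. Each agent weights the others by their rank in order of distance, with a non-integrable weight, and the noise conserves momentum. Every limit of the empirical measure is almost surely a local Maxwellian. Its density and velocity form a global weak solution, with the energy inequality and with no defect measure. No regularity of the limit is assumed, and vacuum is allowed. In dimension $d\ge2$ the result covers the Euler scaling of one fixed microscopic dynamics with summable interactions. For this dynamics we also prove weak-strong uniqueness and flocking of the limit.
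\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A large flock is usually described by a density and a velocity field. The rules postulated for it, such as those of Cucker and Smale \cite{CS}, concern individuals. This paper derives the first description from the second without assuming that the fields stay smooth.

Karper, Mellet and Trivisa \cite{KMT} treated the passage from a kinetic equation to the fields. They added strong noise and strong local alignment to the kinetic Cucker--Smale equation,
\begin{equation}\label{eq:kinetic}
f_t+v\cdot\nabla_xf+\Div_v\big(f(\mathcal A[f]-\nabla\Phi)\big)=\frac1\epsilon\Div_v\big(\nabla_vf+(v-u)f\big),
\end{equation}
where $\mathcal A[f]=\iint K(x,y)(w-v)f(y,w)\,dw\,dy$ and $K$ is smooth and symmetric. They showed that for Maxwellian initial data, as $\epsilon\to0$, the solution approaches
\[
M_{\vr,u}=\vr\,(2\pi)^{-d/2}e^{-|v-u|^2/2},
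\]
where $(\vr,u)$ solves the isothermal Euler equations with an alignment force. Their proof compares $f$ with a Lipschitz solution of that system, so it stops at the first singularity. It also takes \eqref{eq:kinetic} as given. Two questions remain: whether a fluid description survives singularities, and whether it follows from the motion of the individuals.

We answer both questions, in any dimension, for flocks with \emph{topological} communication. This means that the influence of one agent on another depends on how many agents are closer. Such a dependence was observed in starlings \cite{Bal} and was introduced into the Cucker--Smale model by Haskovec \cite{Has}. Let $\T^d$ be the unit torus, with distance $|x-y|$. For a probability measure $\vr$ on $\T^d$ set
\begin{equation}\label{eq:kernel}
\begin{aligned}
m_\vr(x,y)&=\vr\{z:\ |z-x|\le|y-x|\},\\
K_\vr(x,y)&=\tfrac12K(x,y)\big[\psi(m_\vr(x,y))+\psi(m_\vr(y,x))\big].
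\end{aligned}
\end{equation}
The choice $\psi\equiv1$ gives back the kernel of \cite{KMT}. The agents $(x_i,v_i)\in\T^d\times\R^d$, $1\le i\le N$, obey
\begin{equation}\label{eq:particles}
\begin{aligned}
dx_i&=v_i\,dt,\\
dv_i&=\sum_{j\ne i}a_{ij}(v_j-v_i)\,dt-\nabla\Phi(x_i)\,dt+\sum_{j\ne i}\sqrt{2a_{ij}}\,dB_{ij},
\end{aligned}
\end{equation}
with
\[
a_{ij}=\frac1NK_{\vr^N}(x_i,x_j),\qquad \vr^N=\frac1N\sum_i\delta_{x_i}.
\]
Thus $r_{ij}=Nm_{\vr^N}(x_i,x_j)$ is the rank of $j$ as seen from $i$. The $B_{ij}$, $i<j$, are independent Brownian motions in $\R^d$, and $B_{ji}=-B_{ij}$. This is the momentum-conserving noise of dissipative particle dynamics \cite{EW}.

Throughout, $K$ is continuous, symmetric and positive, and $\Phi$ is smooth with $\int e^{-\Phi}dx=1$. The function $\psi:(0,1]\to(0,\infty)$ is continuous and nonincreasing, and
\begin{equation}\label{eq:psi}
\int_0^1\psi(m)\,dm=\infty,\qquad \int_0^1m^\gamma\psi(m)\,dm<\infty,\qquad \gamma=\min\{1,2/d\}.
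\end{equation}
Examples are $\psi(m)=m^{-1-s}$ with $0\le s<\gamma$, and $\psi(m)=1+\nu/m$ with any $\nu>0$. The first condition in \eqref{eq:psi} replaces the parameter $1/\epsilon$ of \eqref{eq:kinetic}.

Theorem \ref{thm:main} states that, as $N\to\infty$, the flock is described for all $t\ge0$ by weak solutions of
\begin{align}
\vr_t+\Div(\vr u)&=0,\label{eq:cont}\\
(\vr u)_t+\Div(\vr u\otimes u)+\nabla\vr&=\int K_\vr(x,y)\vr(x)\vr(y)[u(y)-u(x)]\,dy-\vr\nabla\Phi.\label{eq:moment}
\end{align}
This is the Euler-flocking system of \cite{KMT} with $K$ replaced by $K_\vr$.

\begin{remark}[Euler scaling]\label{rem:scaling}
Let $d\ge2$, $K\equiv1$, $\Phi\equiv0$ and $\psi(m)=m^{-1-1/d}$. Multiply lengths and times by $N^{1/d}$. Then \eqref{eq:particles} describes agents at unit density with the summable weights
\[
\tfrac12\big(r_{ij}^{-1-1/d}+r_{ji}^{-1-1/d}\big),
\]
which do not depend on $N$. In this case Theorem \ref{thm:main} is a hydrodynamic limit in the strict sense: one microscopic dynamics is observed on large scales.
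\end{remark}

Convergence of kinetic models to pressured Euler systems before singularities is known in many forms, by the relative entropy method of \cite{Daf}. See \cite{BV,KMT,CCJ,CH,CK}, and \cite{FK} for the pressureless case. For particle systems, Olla, Varadhan and Yau \cite{OVY} derived the compressible Euler equations, for as long as the solution is smooth and with a kinetic energy of bounded gradient. Deng, Hani and Ma \cite{DHM} reached smooth Euler flows from dilute hard spheres.

Limits that pass through singularities are known for attractive systems with one conservation law \cite{Rez}, and for some one-dimensional systems \cite{FT,LT}. Quastel and Yau \cite{QY} obtained global weak solutions of the \emph{incompressible} Navier--Stokes equations from a lattice gas. For topological models, mean-field limits with regular weights are proved in \cite{BCR}, and Euler alignment systems with singular topological kernels were introduced in \cite{ST}.

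The closest work is that of Fabisiak and Peszek \cite{FP}. They showed that a non-integrable metric kernel forces the noiseless Cucker--Smale dynamics to be monokinetic, and they derived the pressureless fractional alignment system in low dimension. Our first step is a positive temperature analogue of their observation. We know of no earlier derivation of a compressible system with pressure from interacting particles in dimension $d\ge2$ that holds for all times and for large data.

The pressure brings a new difficulty. Without it, velocities obey a maximum principle. With it, a vanishing fraction of the agents might carry a finite amount of kinetic energy, which would leave an unknown measure in \eqref{eq:moment}. Such concentration of $\vr u\otimes u$ is also the classical obstacle for the isothermal Navier--Stokes equations \cite{Lions,PW}. A metric kernel exerts only a bounded friction on agents that sit in a vacuum. A topological kernel exerts an unbounded friction on every small group, wherever it is, and we use this to exclude concentration.

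The theorem does not settle the limit after singularities for the bounded kernels of \cite{KMT}, and it does not cover independent noises. As in \cite{QY}, we do not know that the weak solution is unique in general, so convergence holds along subsequences.

\subsection{Formal derivation of \eqref{eq:cont}--\eqref{eq:moment}}
Write
\[
f^N_t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))},\qquad j^N_t=\frac1N\sum_iv_i(t)\,\delta_{x_i(t)},\qquad v_{ij}=v_i-v_j.
\]
For a vector field $\varphi$ write $\varphi_{ij}=\varphi(x_i)-\varphi(x_j)$. For smooth $\phi$ and $\varphi$ on $\T^d$, It\^o's formula gives
\begin{align}
d\la\vr^N,\phi\ra&=\la j^N,\nabla\phi\ra\,dt,\label{eq:mass}\\
d\la j^N,\varphi\ra&=\Big[\la f^N,v\otimes v:\nabla\varphi-\nabla\Phi\cdot\varphi\ra-\frac1N\sum_{i<j}a_{ij}\,v_{ij}\cdot\varphi_{ij}\Big]dt+d\mathcal M^N,\label{eq:mom}
\end{align}
where $\mathcal M^N$ is a martingale with quadratic variation $2N^{-2}\int_0^t\sum_{i<j}a_{ij}|\varphi_{ij}|^2ds$.

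The total rate $\sum_ja_{ij}$ diverges with $N$, so one expects $f^N\to M_{\vr,u}$. Since
\[
\int v\otimes v\,M_{\vr,u}\,dv=\vr u\otimes u+\vr\,\mathbb I,
\]
the system \eqref{eq:cont}--\eqref{eq:moment} then follows. To make this rigorous we must prove that the limit is Maxwellian, that fast agents carry no energy, and that the strong forces between nearest neighbors transport no momentum.

\subsection*{Organization of the paper:}
Section \ref{S2} introduces the entropies and the notions of solution. The results are stated in Section \ref{S3}, and the hydrodynamic limit is proved in Section \ref{S4}. Appendix \ref{A} constructs the particle dynamics. Appendix \ref{AB} proves weak-strong uniqueness and flocking.

\section{Existence theory}\label{S2}

\subsection{Entropy inequalities}
Let $G=M_{e^{-\Phi},0}$, and define
\[
\F(f)=\iint f\log\frac fG\,dv\,dx,\qquad
\E(\vr,u)=\F(M_{\vr,u})=\int\vr\frac{|u|^2}2+\vr\log\vr+\vr\Phi\,dx.
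\]
We use the dual description of $\E$. For a probability measure $\vr$ and a vector measure $j$, consider
\begin{equation}\label{eq:dual}
\sup\Big\{\la\vr,\alpha-\tfrac12|\beta|^2\ra+\la j,\beta\ra:\ \alpha,\beta\text{ continuous},\ \int e^{\alpha-\Phi}dx\le1\Big\}.
\end{equation}
This equals $\E(\vr,u)$ if $\vr$ is absolutely continuous and $j=\vr u$. Otherwise it is infinite.

Write $Z=(X,V)$ for the configuration, $\mu=G^{\otimes N}$, and $\nabla_{ij}=\nabla_{v_i}-\nabla_{v_j}$. The generator of \eqref{eq:particles} is
\[
\LL=\sum_i\big(v_i\cdot\nabla_{x_i}-\nabla\Phi(x_i)\cdot\nabla_{v_i}\big)+\sum_{i<j}a_{ij}(\nabla_{ij}-v_{ij})\cdot\nabla_{ij}.
\]
In $L^2(\mu)$ the first sum is antisymmetric and the second is symmetric. The entropy dissipation of a density $h$ with respect to $\mu$ is
\[
\D(h)=\sum_{i<j}\int a_{ij}\frac{|\nabla_{ij}h|^2}h\,d\mu.
\]
Call a family of $\R^d$-valued Borel functions $\xi=(\xi_{ij}(t,Z))_{i<j}$ \emph{admissible} if it is $C^1$ in $V$, and if $\xi$ and $\nabla_V\xi$ are locally bounded. Put
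\begin{equation}\label{eq:W}
W_\xi=\sum_{i<j}a_{ij}\big(2v_{ij}\cdot\xi_{ij}-2\nabla_{ij}\cdot\xi_{ij}-|\xi_{ij}|^2\big).
\end{equation}
If $\xi$ has compact support in $V$, an integration by parts shows that
\begin{equation}\label{eq:WD}
\int W_\xi h\,d\mu=\sum_{i<j}\int a_{ij}\big(2\xi_{ij}\cdot\nabla_{ij}h-|\xi_{ij}|^2h\big)d\mu\le\D(h).
\end{equation}

\subsection{Global solutions of the particle system}
The weights $a_{ij}$ jump when two ranks are exchanged, so we work with solutions that are weak in the probabilistic sense. The next result, proved in Appendix \ref{A}, provides such solutions together with an exponential form of the entropy inequality.

\begin{proposition}\label{prop:exist}
For every $N$, the system \eqref{eq:particles} has a global stationary solution with one-time law $\mu$, whose law $\PP_\mu$ has the following property. If $1<p,q<\infty$ and $1/p+1/q=1$, then
\begin{equation}\label{eq:FK}
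\EE_\mu\Big[g(Z_0)\exp\Big(\frac1{pq}\int_0^tW_\xi(s,Z_s)\,ds\Big)h(Z_t)\Big]\le\|g\|_{L^p(\mu)}\|h\|_{L^q(\mu)}
\end{equation}
for all $t\ge0$, all admissible $\xi$ and all $g,h\ge0$.
\end{proposition}

Given a probability density $f_0$ on $\T^d\times\R^d$, set
\[
g_0=(f_0/G)^{\otimes N},\qquad \PP=g_0(Z_0)\,\PP_\mu.
\]
This is a solution of \eqref{eq:particles} whose agents are initially independent with law $f_0$. We call it a \emph{solution with data $f_0$}. Its one-time laws are absolutely continuous. Hence, almost surely and for a.e.\ $t$, each map $j\mapsto r_{ij}$ is a bijection onto $\{1,\dots,N\}$.

\subsection{Weak solutions of the Euler-flocking system}
The alignment force is described by the form
\[
\B_\vr(u,w)=\frac12\iint K_\vr(x,y)\,[u(x)-u(y)]\cdot[w(x)-w(y)]\,d\vr(x)\,d\vr(y).
\]
The following lemma shows that $\B_\vr(\varphi,\varphi)\le C\|\nabla\varphi\|_\infty^2$ for \emph{every} probability measure $\vr$. Let
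\[
\ell_\sigma(x)=\sup\{|x-y|:\ m_\vr(x,y)\le\sigma\},\qquad\sup\emptyset=0.
\]

\begin{lemma}\label{lem:geom}
Let $\vr$ be a probability measure on $\T^d$. Let $A$ be a Borel set and $A^r$ its $r$-neighborhood. Then
\begin{equation}\label{eq:ell}
\int_A\min\{\ell_\sigma,r\}^d\,d\vr\le C\sigma|A^r|.
\end{equation}
Moreover, for every nonincreasing $\chi:(0,1]\to[0,\infty)$,
\begin{equation}\label{eq:geom}
\iint\chi(m_\vr(x,y))\,|x-y|^2\,d\vr(x)\,d\vr(y)\le C\int_0^1m^\gamma\chi(m)\,dm.
\end{equation}
The constant $C$ depends only on $d$.
\end{lemma}

\begin{proof}
The set $\{y:m_\vr(x,y)\le\sigma\}$ is an increasing union of balls of mass at most $\sigma$. Therefore
\begin{equation}\label{eq:rank}
\vr\{y:\ m_\vr(x,y)\le\sigma\}\le\sigma .
\end{equation}
If $|x-z|<\ell_\sigma(x)/2$, the closed ball of radius $2|x-z|$ about $x$ has mass at most $\sigma$. It follows that $m_\vr(z,x)\le\sigma$. By Fubini's theorem, the left side of \eqref{eq:ell} is at most
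\[
C\int_{A^r}\vr\{x:\ |x-z|<\ell_\sigma(x)/2\}\,dz,
\]
and \eqref{eq:rank} bounds the integrand by $\sigma$. This proves \eqref{eq:ell}.

In particular $\int\ell_\sigma^2\,d\vr\le C\sigma^\gamma$. Using \eqref{eq:rank} again,
\[
\iint_{\{m_\vr(x,y)\le\sigma\}}|x-y|^2\,d\vr\,d\vr\le\sigma\int\ell_\sigma^2\,d\vr\le C\sigma^{1+\gamma}.
\]
Integrating over the level sets of $\chi$ gives \eqref{eq:geom}.
\end{proof}

\begin{definition}\label{def:weak}
A pair $(\vr,u)$ is a \emph{global weak solution} of \eqref{eq:cont}--\eqref{eq:moment} with energy bound $E_0$ if the following hold.
\begin{itemize}
\item $\vr(t)$ is a probability density, and $t\mapsto(\vr,\vr u)(t)$ is weakly continuous on $[0,\infty)$.
\item For every $t\ge0$,
\begin{equation}\label{eq:energy}
\E(\vr,u)(t)+\int_0^t\B_\vr(u,u)\,ds\le E_0 .
\end{equation}
\item For every $t\ge0$ and all smooth $\phi$, $\varphi$ on $\T^d$,
\begin{align}
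\Big[\int\vr\phi\,dx\Big]_0^t&=\int_0^t\!\!\int\vr u\cdot\nabla\phi\,dx\,ds,\label{eq:weak1}\\
\Big[\int\vr u\cdot\varphi\,dx\Big]_0^t&=\int_0^t\!\!\int\vr\big[(u\otimes u+\mathbb I):\nabla\varphi-\nabla\Phi\cdot\varphi\big]dx\,ds-\int_0^t\B_\vr(u,\varphi)\,ds.\label{eq:weak2}
\end{align}
\end{itemize}
\end{definition}

These solutions need not be continuous. If $\psi(m)=m^{-1-s}$ and $\vr$ is bounded above and below, then $K_\vr$ is comparable to $|x-y|^{-d-sd}$. A jump of $u$ across a hypersurface therefore has finite dissipation when $s<1/d$.

\section{Main result}\label{S3}

Fix $k>d/2$. We regard $\vr^N$ and $j^N$ as random elements of $C([0,\infty);H^{-k}(\T^d))$. We regard $f^N$ as the random Radon measure $dt\,f^N_t(dx,dv)$, with the vague topology.

\begin{theorem}\label{thm:main}
Let $d\ge1$, and assume that:
\begin{enumerate}
\item $\psi$ satisfies \eqref{eq:psi};
\item $f_0$ is a probability density with $E_0:=\F(f_0)<\infty$;
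\item for each $N$, $Z$ is a solution of \eqref{eq:particles} with data $f_0$.
\end{enumerate}
Then the laws of $(\vr^N,j^N,f^N)$ are tight. Every limit in law is almost surely of the form
\[
(\vr,\ \vr u,\ M_{\vr,u}),
\]
where $(\vr,u)$ is a global weak solution of \eqref{eq:cont}--\eqref{eq:moment} with energy bound $E_0$ and initial data
\[
\vr(0)=\int f_0\,dv,\qquad(\vr u)(0)=\int vf_0\,dv.
\]
No kinetic energy is lost in the limit: for all $T,\delta>0$,
\begin{equation}\label{eq:UI}
\lim_{R\to\infty}\limsup_{N\to\infty}\PP\Big(\int_0^T\la f^N_t,|v|^2\one_{|v|>R}\ra\,dt>\delta\Big)=0.
\end{equation}
\end{theorem}

Taking $f_0=M_{\vr_0,u_0}$ gives an existence result for the limit system.

\begin{corollary}\label{cor:exist}
In every dimension, and for all data with $\int\vr_0\,dx=1$ and $\E(\vr_0,u_0)<\infty$, the system \eqref{eq:cont}--\eqref{eq:moment} has a global weak solution with energy bound $\E(\vr_0,u_0)$.
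\end{corollary}

The next theorem, proved in Appendix \ref{AB}, gives two properties of the limit. Both apply to the dynamics of Remark \ref{rem:scaling}.

\begin{theorem}\label{thm:props}
Let $(\vr,u)$ be a global weak solution with energy bound $E_0$.
\begin{enumerate}
\item Let $d\ge2$ and $\psi(m)=m^{-1-s}$ with $0\le s\le1/d$, and suppose that $E_0=\E(\vr,u)(0)$. If $(\bar\vr,\bar u)\in C^1([0,T]\times\T^d)$ is a solution with the same data and $\bar\vr>0$, then $(\vr,\vr u)=(\bar\vr,\bar\vr\bar u)$ on $[0,T]$.
\item If $\Phi\equiv0$, then $\vr(t)\rightharpoonup1$ and $(\vr u)(t)\rightharpoonup\int(\vr u)(0)\,dx$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

In the setting of part (1), with Maxwellian $f_0$, the whole sequence $(\vr^N,j^N)$ therefore converges in probability for as long as a classical solution exists.

\begin{remark}[Non-integrability is necessary]
Suppose that $\int_0^1\psi<\infty$. Then $N^{-1}\sum_{i\ne j}a_{ij}\le C$, and It\^o's formula gives
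\[
\frac d{dt}\EE\la f^N,|v|^2\ra\le C\big(1+\EE\la f^N,|v|^2\ra\big).
\]
If $\la f_0,|v|^2\ra<d$, this moment stays below a constant smaller than $d$ for a time independent of $N$. Since $\la M_{\vr,u},|v|^2\ra\ge d$, the conclusion of Theorem \ref{thm:main} fails.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{S4}

For $L>0$ let $\psi_L=\min\{\psi,L\}$. This function is continuous on $[0,1]$ if we set $\psi_L(0)=L$. Let $K^L_\vr$, $\B^L_\vr$ and $a^L_{ij}$ be defined with $\psi_L$ in place of $\psi$. Put $\tilde a_{ij}=a_{ij}-a_{ij}^L$; these weights connect near neighbors only. By \eqref{eq:psi},
\[
\Theta_L:=\int_0^1\psi_L\,dm\longrightarrow\infty,\qquad
\omega_L:=\int_0^1m^\gamma(\psi-\psi_L)\,dm\longrightarrow0
\]
as $L\to\infty$. Lemma \ref{lem:geom} gives
\begin{equation}\label{eq:short}
\frac1N\sum_{i<j}\tilde a_{ij}|\varphi_{ij}|^2\le C\omega_L\|\nabla\varphi\|_\infty^2,\qquad
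(\B_\vr-\B^L_\vr)(\varphi,\varphi)\le C\omega_L\|\nabla\varphi\|_\infty^2 .
\end{equation}
We also have $a_{ij}\le C\psi(1/N)/N\le CN$, because $m^2\psi(m)$ is bounded. Finally, define the averaged velocity
\[
u^N_L(t,x)=\frac1{\Theta_L^N}\int\psi_L\big(m_{\vr^N_t}(x,y)\big)\,j^N_t(dy),\qquad
\Theta^N_L=\frac1N\sum_{n=1}^N\psi_L(n/N).
\]
The normalization $\Theta^N_L$ does not depend on the configuration, and it tends to $\Theta_L$. This is the property of ranks on which the proof rests.

A statement holds \emph{with high probability} if its $\PP$-probability tends to $1$ as $N\to\infty$. The theorem follows from the next proposition.

\begin{proposition}\label{prop:key}
There is a constant $C_0$, depending only on $d,K,\psi,\Phi$ and $E_0$, with the following property. Fix $T,L>0$. For each fixed choice of the test functions and parameters, each of the following inequalities holds with high probability.
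\begin{enumerate}
\item \emph{Kinetic energy:} $\sup_{t\le T}\la f^N_t,|v|^2\ra\le C_0$.
\item \emph{Local equilibrium:} if $g(t,x,v)\in\R^d$ is continuous and $\nabla_vg$ is continuous and bounded, then
\begin{equation}\label{eq:stein}
\int_0^T\la f^N_t,\ 2(v-u^N_L)\cdot g-2\Div_vg-|g|^2\ra\,dt\le\frac{C_0}{\Theta_L}.
\end{equation}
\item \emph{Fast agents:} for some $R=R(L,T)$,
\[
\int_0^T\la f^N_t,|v|^2\one_{|v|>R}\ra\,dt\le\frac{3C_0}{\Theta_L}.
\]
\item \emph{Near neighbors:} if $\varphi$ is smooth, then, with $C_{\varphi,T}$ independent of $L$,
\[
\sup_{t\le T}\Big|\int_0^t\frac1N\sum_{i<j}\tilde a_{ij}\,v_{ij}\cdot\varphi_{ij}\,ds\Big|\le C_{\varphi,T}\sqrt{\omega_L}.
\]
\item \emph{Free energy:} if $\alpha,\beta$ are as in \eqref{eq:dual}, $\zeta(s,x,y)=-\zeta(s,y,x)$ is continuous, $p>1$, $\delta>0$ and $t\ge0$, then
\begin{multline*}
\la\vr^N_t,\alpha-\tfrac12|\beta|^2\ra+\la j^N_t,\beta\ra\\
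+\frac1{pN}\int_0^t\sum_{i<j}a^L_{ij}\big(2v_{ij}\cdot\zeta-|\zeta|^2\big)(s,x_i,x_j)\,ds\le E_0+\delta .
\end{multline*}
\end{enumerate}
\end{proposition}

We first deduce the theorem, and then prove the proposition in the rest of the section.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (3) gives \eqref{eq:UI}.

\emph{Step 1: tightness.} The sum in \eqref{eq:mom} splits according to $a_{ij}=a^L_{ij}+\tilde a_{ij}$. The first piece is
\begin{equation}\label{eq:long}
\frac1N\sum_{i<j}a^L_{ij}\,v_{ij}\cdot\varphi_{ij}=\iint K^L_{\vr^N}(x,y)\,[\varphi(x)-\varphi(y)]\cdot j^N(dx)\,\vr^N(dy).
\end{equation}
By part (1), it is bounded by $C_\varphi L$. By Lemma \ref{lem:geom}, the martingale $\mathcal M^N$ has quadratic variation at most $C_\varphi t/N$. Now use part (4). For every $L$, with high probability, $\la j^N_t,\varphi\ra$ is within $C\sqrt{\omega_L}$, uniformly on $[0,T]$, of a function whose Lipschitz constant depends only on $L$ and $\varphi$. Hence $\la j^N,\varphi\ra$ is tight in $C([0,T])$. By \eqref{eq:mass}, so is $\la\vr^N,\phi\ra$.

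Bounded sets of measures are relatively compact in $H^{-k}$, so part (1) gives tightness of $(\vr^N,j^N)$. The measures $f^N$ have mass $T$ on $[0,T]$, so they are tight as well.

Take a subsequence that converges in law. By Skorokhod's theorem we may assume that $(\vr^N,j^N,f^N)\to(\vr,j,f)$ almost surely. Restrict Proposition \ref{prop:key} to countable dense sets of test functions and parameters. After a further extraction, the Borel--Cantelli lemma shows that, almost surely, each of its inequalities holds for all large $N$, and that the martingales tend to zero locally uniformly. From now on we fix such a realization. By part (1), $\int f\,dv=\vr$ and $\int vf\,dv=j$. The initial data are identified by the law of large numbers.

\emph{Step 2: the kernel.} Use part (5) with $\zeta=0$, together with \eqref{eq:dual} and continuity in time. For every $t$ we find that $\vr_t$ is absolutely continuous, that $j_t=\vr_tu_t$, and that $\E(\vr_t,u_t)\le E_0$.

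In particular, spheres are $\vr_t$-null. If $(t_N,x_N,y_N)\to(t,x,y)$, then $\vr^N_{t_N}\rightharpoonup\vr_t$, and so
\[
m_{\vr^N_{t_N}}(x_N,y_N)\longrightarrow m_{\vr_t}(x,y).
\]
It follows that $m_{\vr_t}(x,y)$ is continuous in $(t,x,y)$ and that $m_{\vr^N}\to m_\vr$ uniformly for $t\le T$. Consequently $K^L_{\vr^N}\to K^L_\vr$ uniformly, and
\[
u^N_L\longrightarrow u_L:=\frac1{\Theta_L}\int\psi_L(m_\vr(\cdot,y))\,j(dy)\qquad\text{uniformly on }[0,T]\times\T^d.
\]

\emph{Step 3: the limit is Maxwellian.} Passing to the limit in \eqref{eq:stein} gives
\begin{equation}\label{eq:steinlim}
\int_0^T\la f_t,\ 2(v-u_L)\cdot g-2\Div_vg-|g|^2\ra\,dt\le\frac{C_0}{\Theta_L}
\end{equation}
for all compactly supported $g\in C^1$. After a cutoff in $v$ we may take $g=g(t,x)$. The supremum over such $g$ yields
\[
\int_0^T\!\!\int\vr\,|u-u_L|^2\,dx\,dt\le\frac{C_0}{\Theta_L}.
\]
We may therefore let $L\to\infty$ in \eqref{eq:steinlim}, which gives the same inequality with $u$ in place of $u_L$ and $0$ on the right. Replace $g$ by $\pm\lambda g$, divide by $\lambda$, and let $\lambda\downarrow0$. We obtain
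\[
\nabla_vf+(v-u)f=0
\]
in the sense of distributions. Disintegrating $f$ with respect to $\vr\,dx\,dt$ shows that $f=M_{\vr,u}$.

\emph{Step 4: the energy inequality.} By antisymmetry of $\zeta$, the sum in part (5) depends linearly on $j^N$, as in \eqref{eq:long}. By Step 2, the last term in part (5) converges to
\[
\frac1{2p}\int_0^t\!\!\iint K^L_\vr\,\big(2[u(x)-u(y)]\cdot\zeta-|\zeta|^2\big)\,\vr(x)\vr(y)\,dx\,dy\,ds.
\]
The limiting inequality holds for every $t$, by continuity. The supremum of the last expression over $\zeta$ is $p^{-1}\int_0^t\B^L_\vr(u,u)\,ds$. Take also the supremum over $\alpha$ and $\beta$, and then let $\delta\to0$, $p\to1$ and $L\to\infty$. This proves \eqref{eq:energy}.

\emph{Step 5: the equations.} Equation \eqref{eq:weak1} is the limit of \eqref{eq:mass}. By part (3) and Step 3,
\[
\int_0^t\la f^N,v\otimes v:\nabla\varphi\ra\,ds\longrightarrow\int_0^t\!\!\int\vr\,(u\otimes u+\mathbb I):\nabla\varphi\,dx\,ds.
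\]
The term \eqref{eq:long} converges to $\B^L_\vr(u,\varphi)$. By part (4), equation \eqref{eq:weak2} thus holds with $\B^L_\vr$ in place of $\B_\vr$, up to an error $C_{\varphi,T}\sqrt{\omega_L}$. The Cauchy--Schwarz inequality, \eqref{eq:short} and \eqref{eq:energy} give
\[
\int_0^T\big|(\B_\vr-\B^L_\vr)(u,\varphi)\big|\,ds\le C\|\nabla\varphi\|_\infty\sqrt{TE_0\,\omega_L}.
\]
Letting $L\to\infty$ proves \eqref{eq:weak2}.
\end{proof}

\subsection{The entropy inequality along trajectories}
By the law of large numbers, $N^{-1}\log g_0(Z_0)\to E_0$ in $\PP$-probability. Choose $\delta_N\to0$, with $0<\delta_N\le1$, so slowly that the event
\[
A_N=\{g_0(Z_0)\le e^{N(E_0+\delta_N)}\}
\]
has high probability.

\begin{lemma}\label{lem:path}
Let $\xi$ be admissible, and let $\phi(x,v)$ satisfy $\iint e^\phi G\le1$. Let $p,q$ be conjugate exponents in $(1,\infty)$. Then, for all $t\ge0$ and $\delta>0$,
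\[
\PP\Big(A_N\cap\Big\{\la f^N_t,\phi\ra+\frac1{pN}\int_0^tW_\xi\,ds>E_0+\delta_N+\delta\Big\}\Big)\le e^{-N\delta/q}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:FK} with $g=g_0\one_{A_N}$ and $h=\exp\big(q^{-1}\sum_i\phi(x_i,v_i)\big)$. Since $\int g_0\,d\mu=1$, we have $\|g\|_p\le e^{N(E_0+\delta_N)/q}$. Also $\|h\|_q\le1$. Chebyshev's inequality concludes the proof.
\end{proof}

Exponential estimates under the equilibrium process are a standard tool \cite{KOV,QY}. The link between such bounds and energy inequalities is studied in \cite{GHW}. We will often use the case $\phi=0$, $p=2$, $\delta=1$:
\begin{equation}\label{eq:basic}
\PP\Big(A_N\cap\Big\{\frac1N\int_0^tW_\xi\,ds>C_1\Big\}\Big)\le e^{-N/2},\qquad C_1=2E_0+4 .
\end{equation}

\subsection{(1) The kinetic energy}
Let $Y=e^{|V|^2/8}$, so that $\int Y^2d\mu=2^{dN/2}$. Since $a_{ij}\le CN$, both $|\LL Y|$ and $(\sum_{i<j}a_{ij}|\nabla_{ij}Y|^2)^{1/2}$ are bounded by $CN^2(1+|V|^2)Y$. It\^o's formula, Doob's inequality and stationarity give
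\[
\EE_\mu\sup_{t\le T}Y(Z_t)\le(1+T)\,C^N.
\]
Therefore
\[
\PP\Big(A_N\cap\Big\{\sup_{t\le T}|V_t|^2>C_0N\Big\}\Big)\le(1+T)\,C^Ne^{N(E_0+1)}e^{-C_0N/8}.
\]
This tends to zero if $C_0$ is large enough, independently of $T$.

\subsection{(2) Local equilibrium}
We test the dissipation with a field that depends on one agent at a time. Let $\kappa=\min K>0$, and set
\[
b_{ij}=\frac\kappa{2N}\psi_L(r_{ij}/N),\qquad g_i=g(t,x_i,v_i),\qquad
\xi_{ij}=\frac{b_{ij}g_i-b_{ji}g_j}{a_{ij}}.
\]
This family is admissible. Since $b_{ij}+b_{ji}\le a_{ij}$, the Cauchy--Schwarz inequality gives
\[
a_{ij}|\xi_{ij}|^2\le b_{ij}|g_i|^2+b_{ji}|g_j|^2.
\]
The coefficients do not depend on the velocities, so
\[
a_{ij}\nabla_{ij}\cdot\xi_{ij}=b_{ij}(\Div_vg)_i+b_{ji}(\Div_vg)_j.
\]
It follows that
\begin{equation}\label{eq:Wlower}
W_\xi\ge\sum_{i\ne j}b_{ij}\big(2v_{ij}\cdot g_i-2(\Div_vg)_i-|g_i|^2\big).
\end{equation}
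Adding the terms $j=i$ increases the right side by at most $CL\|\nabla_vg\|_\infty$. When $j\mapsto r_{ij}$ is a bijection,
\[
\sum_jb_{ij}=\frac\kappa2\Theta^N_L,\qquad\sum_jb_{ij}v_j=\frac\kappa2\Theta^N_L\,u^N_L(t,x_i).
\]
Hence, almost surely and for a.e.\ $t$,
\[
\frac1NW_\xi\ge\frac\kappa2\Theta^N_L\,\la f^N_t,\ 2(v-u^N_L)\cdot g-2\Div_vg-|g|^2\ra-\frac{CL\|\nabla_vg\|_\infty}N.
\]
By \eqref{eq:basic}, inequality \eqref{eq:stein} holds with high probability if $C_0\ge4C_1/\kappa$.

The expression $\la f,(v-u)\cdot g-\Div_vg\ra$ is the one in Stein's characterization of Gaussian laws \cite{Stein}. Averaging against a truncated non-integrable kernel is a known route to compactness for nonlocal forms; see \cite{JW}. Here the average is taken over ranks, so the estimate holds uniformly over all configurations, including those with vacuum.

\subsection{(3) Fast agents}
The kernel defining $u^N_L$ is bounded. On the event of part (1), and for large $N$,
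\[
|u^N_L|\le R_L:=2L\sqrt{C_0}/\Theta_L .
\]
Let $R\ge8R_L$. Choose a smooth $\chi:\R^d\to[0,1]$ with $\chi=0$ for $|v|\le R/2$, $\chi=1$ for $|v|\ge R$, and $|\nabla\chi|\le C/R$. Take $g=\chi v$. Then
\[
2(v-u^N_L)\cdot g-|g|^2\ge\chi\big(|v|^2-2R_L|v|\big)\ge\tfrac12\chi|v|^2,\qquad
|\Div_vg|\le C\one_{|v|\ge R/2}.
\]
By \eqref{eq:stein} and Chebyshev's inequality, with high probability,
\[
\frac12\int_0^T\la f^N_t,|v|^2\one_{|v|>R}\ra\,dt\le\frac{C_0}{\Theta_L}+\frac{CC_0T}{R^2}.
\]
It remains to take $R$ so large that the last term is at most $C_0/(2\Theta_L)$.

\subsection{(4) Near neighbors}
Let $S=N^{-1}\sum_{i<j}\tilde a_{ij}v_{ij}\cdot\varphi_{ij}$, and take
\[
\xi_{ij}=\pm\,\omega_L^{-1/2}\,\frac{\tilde a_{ij}}{a_{ij}}\,\varphi_{ij}.
\]
Since $\tilde a_{ij}^2/a_{ij}\le\tilde a_{ij}$, the bound \eqref{eq:short} gives
\[
\frac1NW_\xi\ge\pm2\omega_L^{-1/2}S-C\|\nabla\varphi\|_\infty^2 .
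\]
Fix $t\le T$. By \eqref{eq:basic},
\[
\Big|\int_0^tS\,ds\Big|\le\big(C_1+CT\|\nabla\varphi\|_\infty^2\big)\sqrt{\omega_L}
\]
on $A_N$, outside an event of probability $2e^{-N/2}$. With high probability this therefore holds simultaneously for all $t\in[0,T]\cap N^{-3}\mathbb Z$. On the event of part (1) we have $|S|\le C_\varphi N^2$. The integral thus changes by at most $C_\varphi/N$ between consecutive grid times, and part (4) follows.

\subsection{Proof of Proposition \ref{prop:key}}
Only part (5) remains. The function $\phi=\alpha(x)+\beta(x)\cdot v-|\beta(x)|^2/2$ satisfies
\[
\iint e^\phi G\,dv\,dx=\int e^{\alpha-\Phi}dx\le1.
\]
For $\xi_{ij}=(a^L_{ij}/a_{ij})\,\zeta(s,x_i,x_j)$ we have
\[
W_\xi\ge\sum_{i<j}a^L_{ij}\big(2v_{ij}\cdot\zeta-|\zeta|^2\big)(s,x_i,x_j).
\]
Part (5) now follows from Lemma \ref{lem:path}. \qed

\appendix

\section{Construction of the particle dynamics}\label{A}

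We prove Proposition \ref{prop:exist}. Fix $N$, and let $a^\eta_{ij}(X)$ be mollifications of the bounded functions $a_{ij}(X)$. Let $\LL^\eta$ be the generator with these weights, plus the elliptic term $\eta\,\mu^{-1}\Div_Z(\mu\nabla_Z\,\cdot\,)$. It defines a nondegenerate diffusion with smooth coefficients, bounded diffusion matrix and drift of linear growth. The measure $\mu$ is invariant. Let $\PP^\eta_\mu$ be the stationary law, and define $W^\eta_\xi$ and $\D^\eta$ with the weights $a^\eta_{ij}$.

Assume first that $\xi$ is smooth with compact support in $V$. Assume also that $g,h$ are smooth and lie between two positive constants. The function
\[
h_s(Z)=\EE^\eta\Big[\exp\Big(\frac1{pq}\int_s^tW^\eta_\xi\,ds'\Big)h(Z_t)\ \Big|\ Z_s=Z\Big]
\]
is a bounded positive classical solution of
\[
\partial_sh_s+\LL^\eta h_s+\frac1{pq}W^\eta_\xi h_s=0.
\]
Multiply by $qh_s^{q-1}$ and integrate against $\mu$. This is justified by a cutoff in $V$, since $h_s$ is bounded and $\mu$ is Gaussian. Using $q(q-1)/q^2=1/p$ and \eqref{eq:WD}, we get
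\[
\frac d{ds}\int h_s^q\,d\mu\ge\frac1p\Big(\D^\eta(h_s^q)-\int W^\eta_\xi h_s^q\,d\mu\Big)\ge0 .
\]
Thus $\|h_0\|_q\le\|h\|_q$, and H\"older's inequality gives \eqref{eq:FK} for $\PP^\eta_\mu$.

The laws $\PP^\eta_\mu$ are tight, by Kolmogorov's criterion. Let $\PP_\mu$ be a limit as $\eta\to0$. All of these laws have one-time marginal $\mu$. Consequently, if $b^\eta\to b$ in $L^1(ds\,d\mu)$, then
\[
\Big(Z,\int_0^tb^\eta(s,Z_s)\,ds\Big)\text{ under }\PP^\eta_\mu
\quad\text{converges in law to}\quad
\Big(Z,\int_0^tb(s,Z_s)\,ds\Big)\text{ under }\PP_\mu.
\]
To see this, approximate $b$ in $L^1(ds\,d\mu)$ by continuous functions with compact support.

Apply this with $b^\eta=\LL^\eta\phi$ for $\phi\in C^\infty_c$. It shows that $\PP_\mu$ solves the martingale problem for $\LL$, and hence is a weak solution of \eqref{eq:particles}. Applied with $b^\eta=W^\eta_\xi$, it gives \eqref{eq:FK} for $\xi,g,h$ as above.

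The general case follows by approximation and Fatou's lemma. If $\xi$ is admissible with compact support in $V$, its mollifications make $W_\xi$ converge in $L^1(ds\,d\mu)$. A general admissible $\xi$ is cut off at $|V|\sim n$; along any given continuous path this leaves $W_\xi$ unchanged for large $n$. Finally, $g$ and $h$ are approximated in $L^p(\mu)$ and $L^q(\mu)$. \qed

\section{Weak-strong uniqueness and flocking}\label{AB}

\subsection{Proof of Theorem \ref{thm:props}, part (1)}
Constants in this subsection may depend on $(\bar\vr,\bar u)$. We write $a\asymp b$ when $a/b$ is bounded above and below by positive constants. Put
\[
\tau=sd\in[0,1],\qquad w=u-\bar u,\qquad
\bar A=\bar u_t+\bar u\cdot\nabla\bar u+\nabla\log\bar\vr+\nabla\Phi.
\]
The field $\bar A$ is bounded, and the momentum equation for $(\bar\vr,\bar u)$ reads
\begin{equation}\label{eq:barA}
\int\bar\vr\,\bar A\cdot\varphi\,dx=-\B_{\bar\vr}(\bar u,\varphi).
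\end{equation}
Let
\[
H=\int\vr\log\frac\vr{\bar\vr}\,dx,\qquad \mathcal H=H+\frac12\int\vr|w|^2dx.
\]
By approximation, \eqref{eq:weak1} and \eqref{eq:weak2} extend to time-dependent $C^1$ test functions. Use $\phi=|\bar u|^2/2-\log\bar\vr-\Phi$ and $\varphi=-\bar u$, and add \eqref{eq:energy}. This gives the usual relative entropy inequality
\begin{equation}\label{eq:rel}
\mathcal H(t)+\int_0^t\B_\vr(w,w)\,dt'\le\int_0^t\Big(\mathcal R-\int\vr\,w\otimes w:\nabla\bar u\,dx\Big)dt',
\end{equation}
with remainder
\[
\mathcal R=-\B_\vr(\bar u,w)-\int\vr\,w\cdot\bar A\,dx.
\]
By Young's inequality and Gronwall's lemma, it suffices to prove the following.

\begin{lemma}
Let $\mathcal N^2=\int\vr|w|^2dx+\B_\vr(w,w)$. Then $|\mathcal R|\le C\sqrt H\,\mathcal N$.
\end{lemma}

\begin{proof}
The function $w$ is defined only where $\vr>0$. We replace it by a function defined everywhere, using a Calder\'on--Zygmund decomposition.

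\emph{Step 1: the decomposition.} Let $e=|\vr-\bar\vr|$, and let $e^*$ be its Hardy--Littlewood maximal function. We have $\int\min\{e,e^2\}\,dx\le CH$. Apply the $L^2$ maximal inequality to $e\one_{e\le1}$ and the weak $L^1$ inequality to $e\one_{e>1}$. This gives
\begin{equation}\label{eq:max}
\int\min\{e^*,1\}^2\,dx\le CH.
\end{equation}
For a small constant $c>0$, let $\Omega=\{e^*>c\}$ and $\Gamma=\T^d\setminus\Omega$. Then $|\Omega|\le CH$. If $\Gamma$ is empty, then $H$ is bounded below, and the lemma follows from the Cauchy--Schwarz inequality and Lemma \ref{lem:geom}. So assume that $\Gamma$ is not empty.

If $c$ is small enough, then $\vr\asymp1$ a.e.\ on $\Gamma$, and
\begin{equation}\label{eq:good}
\vr(S)\asymp|S|\quad\text{for every ball or cube $S$ with }\operatorname{dist}(S,\Gamma)\le10\sqrt d\,\operatorname{diam}S.
\end{equation}
Let $\mathcal Q$ be the family of maximal dyadic cubes contained in the open set $\Omega$. The parent of each one meets $\Gamma$, so \eqref{eq:good} applies to it. In particular $\vr(\Omega)\le CH$.

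Let $w_Q$ denote the $\vr$-average of $w$ on a cube $Q$. Define $\tilde w=w$ on $\Gamma$, and $\tilde w=w_Q$ on each $Q\in\mathcal Q$. By Jensen's inequality, $\|\tilde w\|_{L^2}\le C\mathcal N$.

\emph{Step 2: regularity of $\tilde w$.} Let $Q$ be a dyadic cube of side $2^{-n}$ that meets $\Gamma$. By \eqref{eq:good}, $K_\vr\ge c'|Q|^{-1-s}$ on $Q\times Q$ for some $c'>0$. Hence
\begin{align*}
\int_Q|\tilde w-w_Q|^2dx&\le C\int_Q\vr\,|w-w_Q|^2dx\\
&\le C2^{-n\tau}\iint_{Q\times Q}K_\vr\,|w(x)-w(y)|^2\,d\vr\,d\vr .
\end{align*}
On the other dyadic cubes of side $2^{-n}$, the function $\tilde w$ is constant. So $\tilde w$ is within $C2^{-n\tau/2}\mathcal N$, in $L^2$, of a function that is constant on all cubes of this size. Translating such a function by $h$ changes it in $L^2$ by at most $C(2^n|h|)^{1/2}\mathcal N$. Choosing $2^{-n}\asymp|h|^{1/2}$ gives
\[
\|\tilde w(\cdot+h)-\tilde w\|_{L^2}\le C|h|^{\tau/4}\mathcal N.
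\]
Since $\tau\le1$, it follows that
\begin{equation}\label{eq:besov}
\int_{\T^d}|h|^{1-d-\tau}\,\|\tilde w(\cdot+h)-\tilde w\|_{L^2}\,dh\le C\mathcal N .
\end{equation}
As $K_{\bar\vr}\asymp|x-y|^{-d-\tau}$, identity \eqref{eq:barA} extends to $\varphi=\tilde w$ by mollification. Therefore
\begin{equation}\label{eq:R}
\mathcal R=\big[\B_{\bar\vr}(\bar u,\tilde w)-\B_\vr(\bar u,w)\big]+\int(\bar\vr\tilde w-\vr w)\cdot\bar A\,dx.
\end{equation}
The last integral is at most $C\sqrt H\,\mathcal N$. On $\Gamma$ this follows from \eqref{eq:max}. On $\Omega$ it follows from $|\Omega|+\vr(\Omega)\le CH$.

\emph{Step 3: pairs in $\Gamma\times\Gamma$.} Here $\tilde w=w$ and $K_\vr(x,y)\vr(x)\vr(y)\asymp|x-y|^{-d-\tau}$. Moreover $|m_\vr-m_{\bar\vr}|(x,y)\le Ce^*(x)|x-y|^d$, so
\[
\big|K_\vr(x,y)\vr(x)\vr(y)-K_{\bar\vr}(x,y)\bar\vr(x)\bar\vr(y)\big|\le C\,\frac{e^*(x)+e^*(y)}{|x-y|^{d+\tau}}.
\]
The function $|h|^{2-d-\tau}$ is integrable. By the Cauchy--Schwarz inequality and \eqref{eq:max}, these pairs contribute at most $C\sqrt H\,\mathcal N$ to the bracket in \eqref{eq:R}.

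\emph{Step 4: pairs with a point in $\Omega$.} Their contribution to $\B_{\bar\vr}(\bar u,\tilde w)$ is at most $C|\Omega|^{1/2}\mathcal N$, by \eqref{eq:besov}. Their contribution to $\B_\vr(\bar u,w)$ is at most $C\mathcal N(\sum_{Q\in\mathcal Q}I_Q)^{1/2}$, where
\[
I_Q=\iint_{\{x\in Q\text{ or }y\in Q\}}\psi(m_\vr(x,y))\,|x-y|^2\,d\vr\,d\vr .
\]
It remains to show that $I_Q\le C|Q|$. Let $r$ be the side of $Q$.

If $|x-y|\ge r$, then \eqref{eq:good} gives $m_\vr(x,y)\asymp|x-y|^d$. It also bounds by $C\lambda^d$ the mass of every ball of radius $\lambda\ge r$ centered in $Q$. Summing over dyadic distances, these pairs contribute at most $C\vr(Q)\le C|Q|$.

If $|x-y|<r$, then $x$ lies in the triple cube $3Q$. By \eqref{eq:rank}, H\"older's inequality and \eqref{eq:ell},
\[
\iint_{\{x\in3Q,\ |x-y|<r,\ m_\vr(x,y)\le\sigma\}}|x-y|^2\,d\vr\,d\vr
\le\sigma\int_{3Q}\min\{\ell_\sigma,r\}^2\,d\vr\le C\sigma^{1+2/d}|Q|.
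\]
Integrating over the level sets of $\psi$, and using \eqref{eq:psi}, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:props}, part (2)}
When $\Phi\equiv0$, the mean velocity $U=\int\vr u\,dx$ is constant in time. Put $D=\B_\vr(u,u)$. Since $K_\vr\ge\kappa\psi(1)$ and $\E\ge0$,
\[
\int\vr|u-U|^2dx\le C\min\{D,1\},\qquad\int_0^\infty D\,dt\le E_0 .
\]
For $n\in\mathbb Z^d\setminus\{0\}$ let $e_n=e^{2\pi in\cdot(x-Ut)}$, and define
\[
\hat\vr_n=\int\vr\,e_n\,dx,\qquad \hat\jmath_n=\int\vr\,(u-U)\,e_n\,dx.
\]
The weak formulation and Lemma \ref{lem:geom} give
\[
\hat\vr_n'=2\pi i\,n\cdot\hat\jmath_n,\qquad
\hat\jmath_n'=2\pi i\,n\,\hat\vr_n+O(\sqrt D),\qquad
\hat\jmath_n=O(\sqrt D).
\]
Thus $\hat\jmath_n$ is square integrable and uniformly continuous, so it tends to zero. The first equation then gives $\hat\vr_n'\to0$. Integrating the second over $[t,t+1]$ gives $\int_t^{t+1}\hat\vr_n\to0$. Hence $\hat\vr_n\to0$. All nonzero Fourier coefficients of $\vr$ and $\vr u$ therefore tend to zero, which proves the claim. \qed

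\end{document}
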